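\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\B}{\mathcal B}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\pl}{\preccurlyeq}

\begin{document}
\title[The density hypothesis for zeta functions of complexes]{The Density Hypothesis for Zeta Functions of Complexes of Type $\widetilde A_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the density hypothesis for the zeta function $Z(X_\G,u)$ of every finite quotient $X_\G$ of a building of type $\widetilde A_2$ and order $q$ by a free action. If $X_\G$ has $N$ vertices and $1<\sigma\le2$, then at most $N^{2-\sigma+o(1)}$ poles of $Z(X_\G,u)$ lie in $|u|\le q^{-\sigma}$. In particular, the Sarnak--Xue multiplicity bounds hold for all finite index subgroups, congruence or not, of a cocompact lattice in $\PGL_3$ over a nonarchimedean local field. The proof uses no arithmetic.
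\end{abstract}
\maketitle

\section{Introduction}

To a finite connected $(q+1)$-regular graph $X$ one attaches an Euler product $Z(X,u)$ over its primitive closed geodesics. By a theorem of Ihara \cite{Ih}, it equals $1/\det(I-Au+qu^2I)$ up to a power of $1-u^2$, where $A$ is the adjacency matrix. Thus the Riemann hypothesis for $Z(X,u)$ is the Ramanujan property of $X$. For a general graph nothing of this hypothesis survives. In the cyclic covers of a fixed graph, a positive proportion of the poles lie in any given neighborhood of the trivial pole $q^{-1}$. We shall see that dimension two is very different.

Let $\B$ be a building of type $\widetilde A_2$ whose vertex links are projective planes of finite order $q\ge2$. The main example is the Bruhat--Tits building of $\PGL_3(F)$, where $F$ is a local field with residue field of size $q$, but exotic buildings are allowed. Each directed edge of $\B$ has type $1$ or $2$. Throughout, $\G$ is a group of automorphisms of $\B$ such that
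\begin{itemize}
\item[(I)] $\G$ preserves the types of the directed edges, and
\item[(II)] $\G$ acts freely on the vertices, with a finite number $N$ of orbits.
\end{itemize}
Put $X_\G=\G\backslash\B$. Let $A_1,A_2$ be its vertex adjacency matrices for the two types of edges, and let $L_E$ be the matrix which sends a type $1$ edge to its $q^2$ straight continuations. Kang and Li \cite{KL} defined the zeta function of $X_\G$ as an Euler product over straight closed geodesics. It is given by
$$Z(X_\G,u)=\frac1{\det(I-L_Eu)\det(I-L_Eu^2)},$$
and it satisfies an analogue of Ihara's identity.

\begin{theorem}[Kang--Li \cite{KL}]
Let $\G$ be a type-preserving torsion-free cocompact lattice in $\PGL_3(F)$ whose nontrivial elements have tori as centralizers. With $L_B$ the adjacency matrix of directed chambers,
$$\det(I+L_Bu)\,Z(X_\G,u)=\frac{(1-u^3)^{\chi(X_\G)}}{\det(I-A_1u+qA_2u^2-q^3u^3I)}.$$
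\end{theorem}

The condition on centralizers was removed in \cite{KLW}. The identity has since been extended to $\PGL_n$ by Kang--Yu \cite{KY} and to abstract complexes of type $\widetilde A_2$ by Kang--Wang \cite{KW}. Our concern is the location of the poles. Factor
\begin{equation}\label{factor}
\det(I-A_1u+qA_2u^2-q^3u^3I)=\prod_f\prod_{i=1}^3(1-qz_i(f)u),\qquad \max_i|z_i(f)|=q^{t_f},
\end{equation}
where $f$ runs through an orthonormal basis of $N$ joint eigenfunctions of $A_1$ and $A_2$. At most three of them, the trivial ones, have $t_f=1$. The Riemann hypothesis asks that $t_f=0$ for all the others. When it holds, the only poles of $Z(X_\G,u)$ in $|u|<q^{-1}$ are the trivial ones on $|u|=q^{-2}$. It holds for the Ramanujan complexes of \cite{Li} and \cite{LSV}. It fails for some lattices coming from unitary groups in three variables (cf. \cite{Ro}, \cite{EFMP}).

The standard substitute is the {\it density hypothesis}: the number of $f$ with $t_f\ge t$ should be at most $N^{1-t+o(1)}$. In terms of multiplicities of representations, this is the conjecture of Sarnak and Xue \cite{SX}, formulated for congruence subgroups; see Golubev--Kamber \cite{GK} for its variants and uses. The result closest to ours is due to Evra, Feigon, Maurischat and Parzanchevski \cite{EFMP}. Following Marshall \cite{Ma}, they deduce it for congruence families in definite unitary groups in three variables from Rogawski's classification. Other cases include congruence families in $\SL_n(\Z)$ (\cite{Bl}, \cite{AsB}) and in products of copies of $\SL_2$ (\cite{FHMM}). All these proofs are arithmetic. For general lattices of higher rank, the theory of invariant random subgroups (\cite{A7}, \cite{GL}) gives bounds $o(N)$ with no rate. To our knowledge, no power saving was known for arbitrary $\G$.

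We show that the full density hypothesis follows from the local structure of the complex alone.
\smallskip

{\bf Main Theorem.} {\it There is a constant $C$, depending only on $q$, such that for every building $\B$ of type $\widetilde A_2$ and order $q$ and every $\G$ satisfying {\rm (I)} and {\rm (II)},
\begin{equation}\label{main}
\sum_fN^{t_f}\le CN\exp\big(C(\log N)^{9/10}\big).
\end{equation}
For $1<\sigma\le2$, the number of poles of $Z(X_\G,u)$ in the disc $|u|\le q^{-\sigma}$, counted with multiplicity, is at most $6CN^{2-\sigma}\exp(C(\log N)^{9/10})$.}
\smallskip

The bound is uniform over all fields $F$ with the given $q$, all commensurability classes and all level structures. We have not optimized the exponent $9/10$, and we do not treat buildings of other types.

For an irreducible unitary representation $\pi$ of $G=\PGL_3(F)$, let $p(\pi)$ be the infimum of the $p$ for which its smooth matrix coefficients lie in $L^p(G)$. Let $m(\pi,\G)$ be its multiplicity in $L^2(\G\backslash G)$.

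\begin{theorem}\label{SX}
Let $F$ be a nonarchimedean local field of any characteristic, $\G_1$ a cocompact lattice in $G$, $K'$ a compact open subgroup, and $\ve>0$. For every subgroup $\G$ of finite index in $\G_1$ and every $p>2$,
$$\sum_{\pi^{K'}\ne0,\ p(\pi)\ge p}m(\pi,\G)\le C(\G_1,K',\ve)\,[\G_1:\G]^{2/p+\ve}.$$
\end{theorem}

It also follows that in every large $X_\G$ almost all pairs of vertices are at distance $(\frac12+o(1))\log_qN$, the least value allowed by volume growth. For Ramanujan complexes results of this kind are in \cite{LLP}.

Here is the idea of the proof. If (\ref{main}) fails, then for a suitable $n$ the closed geodesics of type $(n,n)$ are governed by the eigenfunctions with $t_f$ near one value $t$, where $0<t\le2/3$. Each such geodesic lies in a flat cylinder. Choose a cylinder at random, take two antipodal vertices $x,y$ on it, and let $q^k$ be the number of geodesics of the corresponding type from $x$ to $y$ in $X_\G$. We show that $k$ hardly changes when $x$ moves around the cylinder, and that the effects of moving $x$ and moving $y$ add up. Because $t>0$, the initial directions of these geodesics fill a set of dimension greater than one in a projective plane. The axis of the cylinder is the line through two such directions, so it is nearly equidistributed. Because $t<1$, this forces $k$ to drop as $x$ moves one way along the axis. Sliding $x$ and $y$ far enough makes $k$ negative, which is absurd.

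The strategy was suggested by the high entropy method of Einsiedler--Katok \cite{EK} and by its application to positive square-integrable eigenfunctions in \cite{FL} and \cite{EFLO}, although we use no result of ergodic theory. The incidence estimate in \S2 is an $L^2$ argument of Marstrand type. It rests on the operators used for strong property (T) by Lafforgue \cite{La} and by L\'ecureux, de la Salle and Witzel \cite{LSW}. Motion around the cylinder is controlled by Carne's method \cite{Ca}.

The sections are arranged in the following way. In \S2 we recall the geometry of $\B$ and prove the incidence estimate. Bounds for Hecke operators are collected in \S3, and the flat cylinders are counted in \S4. The local behavior of $k$ is the subject of \S5. The Main Theorem is proved in \S6 and its consequences in \S7. The letter $C$ and all implied constants depend only on $q$, and $C$ may change from line to line.

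\section{Geodesics and incidences in $\B$}

\subsection{Types of geodesics}
Let $\A$ be the plane tiled by equilateral triangles of side $1$. Its vertex set is $\Lambda=\Z\om_1+\Z\om_2$, where $\om_1,\om_2$ make the angle $\pi/3$. The type $1$ edges have the directions $\om_1$, $\om_2-\om_1$, $-\om_2$, and their reverses have type $2$. The Weyl group $S_3$ permutes these three directions. We write $(a,b)=a\om_1+b\om_2$ and
$$|(a,b)|=a+b,\qquad (a,b)^*=(b,a),\qquad \rho=(1,1),\qquad h=(1,-1).$$
We order $\Lambda$ coordinatewise and call $\la$ {\it dominant} if $\la\ge0$. The dominant vector in the Weyl orbit of $\la$ is denoted by $\la^+$.

A {\it chart} is an isometric simplicial embedding $\phi:\A\to\B$ preserving the types of edges. For vertices $x,y$ of $\B$ there is a unique dominant $\la=\tau(x,y)$ such that some chart takes $0,\la$ to $x,y$. We use the following standard facts (see \cite{AB}, \cite{CM}).
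\begin{itemize}
\item[(B1)] $\tau(\phi(p),\phi(p'))=(p'-p)^+$; in particular $\tau(y,x)=\tau(x,y)^*$. The Euclidean distance between $\tau(x,y)$ and $\tau(x,y')$ is at most the CAT(0) distance between $y$ and $y'$.
\item[(B2)] If $p\le p'$, the restriction of a chart $\phi$ to $\{p''\colon p\le p''\le p'\}$ is determined by $\phi(p)$ and $\phi(p')$.
\item[(B3)] Let $\tau(x,y)=\la$. The $D=q^2+q+1$ type $1$ edges $y\to y'$ fall into groups of sizes $q^2$, $q$, $1$, on which $\tau(x,y')$ equals $(\la+\om_1)^+$, $(\la-h)^+$, $(\la-\om_2)^+$, respectively. The number of $y$ with $\tau(x,y)=\la$ lies between $q^{2|\la|}$ and $3q^{2|\la|}$.
\item[(B4)] Suppose $\tau(x,y)=(a,0)$ and $\tau(y,y')=(0,b)$, and the segments from $y$ to $x$ and to $y'$ begin with different edges. Then some chart takes $0,(a,0),(a,b)$ to $x,y,y'$.
\end{itemize}
Every statement has a {\it dual}, obtained by interchanging the two types. Duality interchanges $\om_1$ and $\om_2$, fixes $\rho$, and sends $h$ to $-h$.

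\subsection{Points and lines of level $s$}
Fix a vertex $x$ of $\B$. A {\it point of level} $s$ is a vertex $\xi$ with $\tau(x,\xi)=(s,0)$, and a {\it line of level} $s$ is a vertex $\ell$ with $\tau(x,\ell)=(0,s)$. They are {\it incident} if $\tau(\xi,\ell)=(s,0)$. For $r\le s$, let $\xi_r$ be the point of level $r$ on the segment from $x$ to $\xi$. There are $D$ points of level $1$, and each point of positive level has $q^2$ continuations to the next level. The following counts are known (cf. \cite[\S4.1]{LSW}); we include a proof.

\begin{lemma}\label{counts}
At level $s\ge1$, each point is incident to $(q+1)q^{s-1}$ lines, and each line to as many points. If $\xi_r=\xi'_r$ and $\xi_{r+1}\ne\xi'_{r+1}$, then exactly $q^r$ lines are incident to both $\xi$ and $\xi'$.
\end{lemma}

\begin{proof}
Call a type $1$ edge $y\to y'$ {\it tangent} if $\tau(x,y')=\tau(x,y)-h$. A path of $s$ type $1$ edges from a point to a line of level $s$ consists of tangent edges by (B3), and it is a geodesic segment by (B1). So the lines incident to $\xi$ correspond bijectively to the paths of $s$ tangent edges starting at $\xi$. By (B3) there are $(q+1)q^{s-1}$ such paths. The count for lines is dual.

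Now let $v=\xi_r=\xi'_r$ and $a=s-r$. By the dual of (B4), a chart $\phi$ takes $0,a\om_2,a\rho$ to $\xi,v,\xi'$. The vertex $v'=\phi(a\om_1)$ satisfies $\tau(\xi,v')=\tau(\xi',v')=(a,0)$ and $\tau(v,v')=(0,a)$. The edges from $v$ toward $\xi$ and toward $v'$ lie in a common chamber. When $r>0$, the edges from $v$ toward $\xi$ and toward $x$ do not. Hence $\tau(x,v')=(r,a)$ by (B4). The $q^r$ paths of $r$ tangent edges starting at $v'$ therefore end at $q^r$ distinct lines incident to both $\xi$ and $\xi'$.

Fix $\xi$ and add these lower bounds over all $\xi'$, including $\xi'=\xi$. The result is
$$(q+1)q^{2s-1}+\sum_{r=1}^{s-1}(q^2-1)q^{2(s-r-1)}q^r+(q+1)q^{s-1}=\big((q+1)q^{s-1}\big)^2.$$
By the first assertion this is the exact total. So all the lower bounds are equalities.
\end{proof}

The next proposition says that a measure of dimension greater than one gives roughly the expected mass to most lines.

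\begin{proposition}\label{incidence}
Let $1\le r_0\le s$ and $0<\ve\le1$. Let $\mu$ be a measure of total mass at most $1$ on the points of level $s$. Suppose $\mu\{\xi:\xi_r=v\}\le\ve q^{-r}$ for every $r_0\le r\le s$ and every point $v$ of level $r$. Then the mass $\mu(\ell)$ of the set of points incident to $\ell$ satisfies
$$\mu(\ell)^2\le8q^{2r_0-2s}+e(\ell),\qquad\text{where } e(\ell)\ge0\text{ and }\sum_\ell e(\ell)\le2s\ve.$$
\end{proposition}

\begin{proof}
Write $\mu=\mu_0+\mu_1$, where $\mu_0$ is obtained by averaging $\mu$ over the fibers of $\xi\mapsto\xi_{r_0}$. Each point has $\mu_0$-mass at most $q^{-r_0}q^{-2(s-r_0)}$, so $\mu_0(\ell)\le2q^{r_0-s}$.

By Lemma \ref{counts}, the number of lines incident to $\xi$ and $\xi'$ is $\sum_{r=0}^sc_r\mathbf 1[\xi_r=\xi_r']$ with constants $0\le c_r\le q^r$. Hence
$$\sum_\ell\mu_1(\ell)^2=\sum_{r=0}^sc_r\sum_v\mu_1\{\xi_r=v\}^2 .$$
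The inner sum vanishes for $r\le r_0$. For $r>r_0$ it is at most $\sum_v\mu\{\xi_r=v\}^2\le\ve q^{-r}$, since subtracting averages is an orthogonal projection. Take $e(\ell)=2\mu_1(\ell)^2$.
\end{proof}

\section{Hecke operators on $X_\G$}

\subsection{Eigenvalues}
Fix a lift $\tilde x$ of each vertex $x$ of $X_\G$. For dominant $\la$, let $A_\la(x,y)$ be the number of lifts $y'$ of $y$ with $\tau(\tilde x,y')=\la$. Thus $A_i=A_{\om_i}$, and the transpose of $A_\la$ is $A_{\la^*}$. The matrices $A_1,A_2$ commute, and each $A_\la$ is a polynomial in them (\cite{CM}, \cite{Pa}).

Let $f$ be as in (\ref{factor}), with $A_1f=\alpha f$ and $A_2f=\bar\alpha f$. Then $z_1z_2z_3=1$, and the multiset $\{z_i\}$ is stable under $z\mapsto1/\bar z$. So either all $|z_i|=1$, or $t_f>0$ and we may order the $z_i$ so that
\begin{equation}\label{shape}
(z_1,z_2,z_3)=(q^{t_f}\zeta,\ \zeta^{-2},\ q^{-t_f}\zeta),\qquad|\zeta|=1.
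\end{equation}
The next lemma is the property (T) bound of Cartwright, M\l otkowski and Steger \cite{CMS}.

\begin{lemma}\label{T}
Either $t_f\le1/2$, or $t_f=1$ and $f$ is multiplied by a fixed cube root of unity along every type $1$ edge. The second case occurs for at most three $f$.
\end{lemma}

\begin{proof}
The incidence matrix of a projective plane of order $q$ has singular value $q+1$ on the constants and $\sqrt q$ on their orthogonal complement. Apply this to the restrictions of $f$ to the type $1$ and the type $2$ neighbors of a vertex. Summing over the vertices and using the Cauchy--Schwarz inequality gives
$$(q+1)\,|\alpha-\bar\alpha^2/D|\le\sqrt q\,(D-|\alpha|^2/D).$$
On the other hand, expanding with $\alpha=q\sum z_i$ and $\bar\alpha=q\sum z_i^{-1}$ gives
$$q(D^2-|\alpha|^2)^2-(q+1)^2|D\alpha-\bar\alpha^2|^2=qD\prod_{i\ne i'}(q-z_i/z_{i'}).$$
So this product is nonnegative. In case (\ref{shape}) it equals
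$$(q-q^{2t_f})(q-q^{-2t_f})\,|q-q^{t_f}\zeta^3|^2\,|q-q^{-t_f}\zeta^3|^2 .$$
Thus $t_f\le1/2$ unless $t_f=1$ and $\zeta^3=1$. In that case $\alpha=D\zeta$, and the maximum principle on the connected complex $X_\G$ finishes the proof.
\end{proof}

Macdonald's formula holds for every building of type $\widetilde A_2$ (\cite{CM}, \cite{Pa}). It says that the eigenvalue of $A_\la$ at $f$, for $\la=(a,b)$, is
\begin{equation}\label{mac}
\widehat A_\la(f)=\frac{q^{|\la|}}{W_\la}\sum_{S_3}z_1^{a+b}z_2^{b}\prod_{i<i'}\frac{1-q^{-1}z_{i'}/z_i}{1-z_{i'}/z_i}.
\end{equation}
The sum is over the permutations of the $z_i$, and $W_\la\ge1$ is a constant equal to $1$ when $a,b>0$. Expanding the numerators expresses the sum through eight characters of $\SL_3(\mathbb C)$, with highest weights at bounded distance from $\la$. Hence
\begin{equation}\label{eig}
|\widehat A_\la(f)|\le C(1+|\la|)^3q^{(1+t_f)|\la|}.
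\end{equation}
For real $n\ge0$ put
$$S(n)=\sum_fq^{2t_fn}.$$
The left side of (\ref{main}) is $S(\frac12\log_qN)$.

\subsection{Comparison with the random walk}
Put $M=(A_1+A_2)/q$ and $m(t)=2(1+q^t+q^{-t})$. The eigenvalue of $M$ at $f$ has absolute value at most $m(t_f)$. Inequalities between matrices are meant entrywise.

\begin{proposition}\label{walk}
Let $0<t\le1$ and $r\ge1$. There are integers $1\le R\le R_0\le C(rt^{-1}+t^{-2})$ such that
$$A_{r\rho}\le4R_0^2(r+1)^8\,q^{2(1+t)r}\,\big(M/m(t)\big)^{2R}.$$
\end{proposition}

\begin{proof}
By (B3) and its dual, $q^{-|\la|}A_\la M\ge\sum_\nu q^{-|\nu|}A_\nu$, where $\nu$ runs over the dominant neighbors of $\la$ in $\A$. Hence $M^R\ge n_R(\la)q^{-|\la|}A_\la$, where $n_R(\la)$ counts the walks of length $R$ from $0$ to $\la$ through dominant vectors.

Let $\chi_\la(t)$ be the character of $\SL_3(\mathbb C)$ of highest weight $\la$, evaluated at ${\rm diag}(q^t,1,q^{-t})$. Pieri's rule gives $\sum_\nu\chi_\nu(t)=m(t)\chi_\la(t)$. So $n_R(\la)\chi_\la(t)/m(t)^R$ is the law at time $R$ of a Markov chain which starts at $0$ and moves along the edges of $\A$ (cf. \cite{Bi}).

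Since $\chi_\la(t)\le\chi_\la(0)q^{t|\la|}$, the probability that $|\la|<r$ at time $R_0$ is at most $q^{tr}(m(0)/m(t))^{R_0}$. As $\log(m(t)/m(0))\ge t^2/C$, this is at most $1/2$ for some $R_0$ of the stated size. The chain then visits the line $|\la|=r$ by time $R_0$ with probability at least $1/2$. So it is at some $\la$ with $|\la|=r$, at some time $R\le R_0$, with probability at least $1/(2R_0(r+1))$. Using $\chi_\la(0)\le(r+1)^3$, we get
$$A_\la\le2R_0(r+1)^4q^{(1+t)r}(M/m(t))^R.$$
The transpose $A_{\la^*}$ obeys the same bound, and $A_{r\rho}=A_{\la+\la^*}\le A_\la A_{\la^*}$.
\end{proof}

We need a form of the Carne--Varopoulos inequality in which positivity replaces a bound on the operator norm.

\begin{proposition}\label{carne}
Let $Y$ be a positive multiple of $M$ and let $R\ge1$. Let $0\le\psi,\psi'\le\Phi$ be functions on the vertices of $X_\G$, where the supports of $\psi$ and $\psi'$ are at graph distance at least $d>0$. Then
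$$\langle Y^{2R}\psi,\psi'\rangle\le2\exp(-d^2/8R)\,\langle(I+Y^{4R})\Phi,\Phi\rangle.$$
\end{proposition}

\begin{proof}
Let $b_i$ be the probability that a sum of $2R$ independent random signs equals $i$, and let $T_i$ be the Chebyshev polynomials. Then $x^{2R}=\sum_ib_iT_{|i|}(x)$. The terms of degree less than $d$ contribute nothing to the left side, so we may replace $Y^{2R}$ by $g(Y)$, where $g=\sum_{|i|\ge d}b_iT_{|i|}$.

For real $x$ write $\max(1,|x|)=\cosh y$ with $y\ge0$, so that $|T_{|i|}(x)|\le e^{|i|y}$. For $\theta>0$, the convexity of $\log\cosh$ gives
$$|g(x)|\le2e^{-\theta d}\cosh(y+\theta)^{2R}\le2e^{-\theta d}(\cosh2y\cosh2\theta)^R\le2e^{-\theta d+2R\theta^2}(\cosh y)^{4R}.$$
With $\theta=d/4R$ this yields $|g(x)|\le2\exp(-d^2/8R)(1+x^{4R})$. Now apply the spectral theorem and the Cauchy--Schwarz inequality. Since $Y$ has nonnegative entries, the quadratic form of $I+Y^{4R}$ is at least as large at $\Phi$ as at $\psi$ or $\psi'$.
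\end{proof}

\section{Periodic flats in $X_\G$}

\subsection{Operators on directed chambers}
A {\it directed chamber} is a triple $(x_0,x_1,x_2)$ of vertices of $\B$ such that $x_0\to x_1\to x_2\to x_0$ are type $1$ edges. Let $V$ be the space of $\G$-invariant functions on directed chambers. It has dimension $(q+1)DN$. Define a unitary operator $J$ and a self-adjoint operator $T$ on $V$ by
$$Jg(x_0,x_1,x_2)=g(x_1,x_2,x_0),\qquad Tg(x_0,x_1,x_2)=\sum_{x_0'\ne x_0}g(x_0',x_1,x_2).$$
Put $L_1=(TJ^{-1})^2$ and $L_2=(TJ)^2$.

For a chart $\phi$, let $c_\phi(p)=(\phi(p),\phi(p+\om_1),\phi(p+\om_2))$, and call $c_\phi(\la)$ a {\it $\la$-translate} of $c_\phi(0)$. Then $L_i$ sums a function over the $\om_i$-translates of a directed chamber. Lengths of dominant translations add in the extended affine Weyl group. Hence $L_1$ and $L_2$ commute, and $L_1^aL_2^b$ sums over the $(a,b)$-translates. On functions depending only on the edge $x_0\to x_1$, the operator $L_1$ acts as $L_E$.

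For $\PGL_3(F)$, the spectra of $L_E$ and $L_B$ were found by representation theory in \cite{KLW}. We need the following elementary version.

\begin{proposition}\label{spectrum}
There is a decomposition $V=V_0\oplus\bigoplus_fV_f$, stable under $L_1$ and $L_2$, with the following properties.
\begin{itemize}
\item[(1)] $\dim V_f\le6$. On $V_f$, the eigenvalues of $L_1$ are among the $qz_i$, and those of $L_2$ are among the $q/z_i$.
\item[(2)] If $t_f>0$, then $q^{2+2t_f}$ is an eigenvalue of $L_1L_2$ on $V_f$.
\item[(3)] On $V_0$, both $L_1$ and $L_2$ have spectral radius at most $q$.
\end{itemize}
\end{proposition}

\begin{proof}
(1) Let $g_i(x_0,x_1,x_2)=f(x_i)$ and $g_i'=J^iTg_0$ for $i=0,1,2$, and let $V_f$ be the span of these six functions. Counting in the links gives
\begin{gather*}
Tg_0=g_0',\qquad Tg_1=qg_1,\qquad Tg_2=qg_2,\qquad Tg_0'=(q-1)g_0'+qg_0,\\
Tg_1'=\bar\alpha g_2-g_1-g_1',\qquad Tg_2'=\alpha g_1-g_2-g_2'.
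\end{gather*}
For instance, $Tg_1'$ sums $f$ over the type $2$ neighbors of $x_2$ which are not adjacent to $x_0$. So $V_f$ is stable under $T$ and $J$. Applying $TJ$ repeatedly to $g_0$ shows that $g_0$ is a cyclic vector for $TJ$ and that
$$(L_2^3-\bar\alpha L_2^2+q\alpha L_2-q^3)g_0=0.$$
This relation and its dual prove (1).

Summing any of the six functions over the directed chambers with given $x_0$ produces a multiple of $f(x_0)$. Hence $V_f$ is orthogonal to the cyclic vector of $V_{f'}$ for $f'\ne f$, and so to $V_{f'}$. Let $V_0$ be the orthogonal complement of $\bigoplus_f V_f$.

(2) For $n\ge1$, summing $(L_1L_2)^ng_0$ over the directed chambers with given $x_0$ produces $q^3A_{n\rho}f(x_0)$. By (\ref{shape}) and (\ref{mac}), $\widehat A_{n\rho}(f)$ is asymptotic to a nonzero multiple of $q^{(2+2t_f)n}$. By (1), the eigenvalues of $L_1L_2$ on $V_f$ have the form $q^2z_i/z_{i'}$. The only one of these which is large enough is $q^2z_1/z_3=q^{2+2t_f}$.

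(3) The projection $\Pi=(T+I)/(q+1)$ averages over $x_0$, and $J\Pi J^{-1}$ averages over $x_1$. A function in $V_0$ has mean zero on the link of each $x_2$. The singular values of the projective plane therefore give $\Pi J\Pi J^{-1}\Pi=q(q+1)^{-2}\Pi$ on $V_0$. So $(q+1)q^{-1/2}\Pi J$ is unitary on $\Pi V_0$. If $\psi$ is an eigenvector with eigenvalue $\theta$, then
$$T\psi=q\psi,\qquad TJ\psi=\sqrt q\,\theta\psi-J\psi,\qquad TJ^2\psi=\sqrt q\,\bar\theta\psi-J^2\psi.$$
Thus $TJ$ is annihilated on the span of $\psi,J\psi,J^2\psi$ by the polynomial $(x-\sqrt q\,\theta)(x^2+\sqrt q\,\bar\theta)$. On the orthogonal complement of all these spans in $V_0$ we have $T=-I$. So $TJ$ has spectral radius at most $\sqrt q$ on $V_0$. The same holds for $TJ^{-1}$ by duality.
\end{proof}

\subsection{The number of periodic flats}
A {\it flat of period} $n\ge1$ is the $\G$-orbit of a chart $\phi$ such that, for some $\g\in\G$, we have $\phi(p+n\rho)=\g\phi(p)$ for all $p$. We write $\bar\phi(p)$ for the image of $\phi(p)$ in $X_\G$. By (II) and (B2), the chart $\phi$ is determined by any pair $\phi(p),\phi(p+n\rho)$. Let $P_n$ be the number of flats of period $n$.

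\begin{proposition}\label{flats}
We have $P_n\le Cq^{2n}S(n)$. If $S(n)\ge CN$, then $P_n\ge\frac12q^{2n}S(n)$.
\end{proposition}

\begin{proof}
The trace of $(L_1L_2)^n$ counts the pairs $(c,\g)$, with $c$ in a set of representatives of the directed chambers, such that $\g c$ is an $n\rho$-translate of $c$. Since lengths add, such a pair determines a unique chart with $c_\phi(in\rho)=\g^ic$ for all $i\in\Z$. This chart has period $n$ by (B2). Hence $P_n=\Tr(L_1L_2)^n$.

Proposition \ref{spectrum} now gives the upper bound. It also shows that every eigenvalue of $L_1L_2$ on $V_f$ is either $q^{2+2t_f}$ or of absolute value at most $q^{2+t_f}$. Using parts (2) and (3), we obtain
$$q^{-2n}P_n\ge S(n)-C\sum_fq^{t_fn}\ge S(n)-C\sqrt{NS(n)}.$$
The lower bound follows.
\end{proof}

\section{Counting geodesics along a random flat}

\subsection{The choice of the period}
Put $H=\log_qN$. Until a contradiction is reached in \S6.2, we assume that $H$ is sufficiently large in terms of $q$ and that
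\begin{equation}\label{false}
\log_qS(H/2)\ge H+6H^{0.9}.
\end{equation}
We use four scales,
$$\eta=H^{0.23},\qquad r_0=\lfloor H^{0.335}\rfloor,\qquad j=\lfloor H^{0.34}\rfloor,\qquad W=H^{0.445}.$$
Vertices will be moved by about $j$, with errors of size $\eta$ in the logarithms of the counts. We write $U\pl U'$ for $U\le H^CU'$.

\begin{lemma}\label{period}
There are an even integer $n\in[H/3,H/2]$ and a number $t\in[H^{-0.1},2/3]$ such that $P_n\ge\frac12q^{2n}S(n)$ and
\begin{equation}\label{slope}
S(n+s)\le q^{2ts+1}S(n)\qquad\text{for all real }|s|\le W.
\end{equation}
\end{lemma}

\begin{proof}
The function $\Psi=\log_qS$ is convex, with $\Psi(0)=H$ and $0\le\Psi'\le2$. By (\ref{false}), $\Psi\ge H+4H^{0.9}$ on the interval $[H/2-H^{0.9},H/2]$. This interval contains at least $H^{0.9}/3W$ disjoint intervals $[n-W,n+W]$ with $n$ even. On one of them $\Psi'$ varies by at most $6WH^{-0.9}$. Choose this $n$ and put $t=\Psi'(n)/2$.

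Since $6W^2H^{-0.9}\le1$, we have (\ref{slope}). Convexity gives $2t\ge(\Psi(n)-H)/n\ge8H^{-0.1}$. Moreover, $t$ is the mean of the $t_f$ with weights $q^{2t_fn}$. The trivial eigenfunctions have total weight at most $3N=o(S(n))$, so $t\le2/3$ by Lemma \ref{T}. The bound on $P_n$ comes from Proposition \ref{flats}.
\end{proof}

Fix these $n$ and $t$, and put $P=P_n$ and $w=(n/2)\rho$. Let $\la_1,\dots,\la_i$ be at most four dominant vectors such that $l=|\la_1|+\dots+|\la_i|$ is within $2W$ of $2n$. By (\ref{eig}) and Lemma \ref{period},
\begin{equation}\label{trace}
\Tr(A_{\la_1}\cdots A_{\la_i})\pl q^lS(l/2)\pl q^{(1+t)(l-2n)}P.
\end{equation}
This suggests the normalization
$$K_\la=q^{-(1+t)(|\la|-n)}A_\la .$$
In particular $\sum_{x,y}K_\la(x,y)^2\pl P$ whenever $|\la|=n+O(j)$.

Choose a flat $\phi$ of period $n$ uniformly at random. Its law is invariant under the translations of $\Lambda$. Let $p_0\le p_1\le\dots\le p_i=p_0+2w$, and let $x_0,x_1,\dots,x_i=x_0$ be vertices of $X_\G$. Choosing the lifts $\phi(p_1),\dots,\phi(p_i)$ one after another, we see that
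\begin{equation}\label{law}
{\rm Prob}\big(\bar\phi(p_a)=x_a\text{ for all }a\big)\le P^{-1}\prod_{a=0}^{i-1}A_{p_{a+1}-p_a}(x_a,x_{a+1}).
\end{equation}

Call a pair $(p,p')$ in $\Lambda$ {\it admissible} if both coordinates of $p'-p-w$ have absolute value at most $100j$. Then $(p',p+2w)$ is admissible too. For such a pair define the random variable
$$k(p,p')=\log_qK_{p'-p}\big(\bar\phi(p),\bar\phi(p')\big).$$
If $|\la|=n$, then $2w-\la=\la^*$. Hence
\begin{equation}\label{exact}
k(p,p')=k(p',p+2w)\quad\text{and}\quad0\le k(p,p')\le2n+2\qquad\text{when }|p'-p|=n.
\end{equation}

A quantity is {\it negligible} if, for every $c$, it is at most $H^{-c}$ once $H$ is large in terms of $c$ and $q$. An event holds {\it with overwhelming probability} if its complement has negligible probability.

\subsection{Two first moment estimates}

\begin{lemma}\label{lip}
Let $p_1\le p_0$, with $(p_0,p')$ and $(p_1,p')$ admissible. With overwhelming probability,
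$$|k(p_0,p')-k(p',p_1+2w)|\le|p_0-p_1|+\eta.$$
In particular, with overwhelming probability $k(p,p')$ is within $\eta$ of $k(p',p+2w)$, and $k(p_0,p')$ is within $|p_0-p_1|+2\eta$ of $k(p_1,p')$.
\end{lemma}

\begin{proof}
Put $\beta=p_0-p_1$, $\la=p'-p_0$ and $\la'=2w-\la-\beta$. By (\ref{law}), the probability that $\bar\phi$ takes $p_1,p_0,p'$ to $x_1,x_0,y$ is at most
$$P^{-1}q^{-(1+t)|\beta|}A_\beta(x_1,x_0)K_\la(x_0,y)K_{\la'}(y,x_1).$$
The row and column sums of $A_\beta$ are at most $3q^{2|\beta|}$. So both $K_\la(x_0,y)/K_{\la'}(y,x_1)$ and its reciprocal have expectation $\pl q^{|\beta|}$. Apply Markov's inequality.
\end{proof}

\begin{lemma}\label{super}
Let $p_1\le p_0$ and $p_0'\le p_1'$, with all four pairs $(p_a,p_b')$ admissible. With overwhelming probability,
$$k(p_1,p_0')+k(p_0,p_1')\le k(p_0,p_0')+k(p_1,p_1')+2\eta.$$
\end{lemma}

\begin{proof}
Put $\beta=p_0-p_1$, $\beta'=p_1'-p_0'$ and $\la=p_0'-p_0$. By (\ref{law}), the expectation of
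$$q^{\,k(p_1,p_0')+k(p_0,p_1')-k(p_0,p_0')-k(p_1',p_1+2w)}$$
is at most
$$P^{-1}q^{-(1+t)(|\beta|+|\beta'|)}\sum_{x_0,x_1,y_0,y_1}A_\beta(x_1,x_0)K_{\la+\beta'}(x_0,y_1)K_{\la+\beta}(x_1,y_0)A_{\beta'}(y_0,y_1).$$
The sum is the trace of a product of four matrices, and (\ref{trace}) shows that the whole expression is $\pl1$. Apply Markov's inequality, and then replace $k(p_1',p_1+2w)$ by $k(p_1,p_1')$ using Lemma \ref{lip}.
\end{proof}

\subsection{Moving in the direction of the period}

\begin{proposition}\label{around}
Let $(p,p')$ and $(p,p'+r\rho)$ be admissible. With overwhelming probability,
$$|k(p,p'+r\rho)-k(p,p')|\le2\eta.$$
\end{proposition}

\begin{proof}
We may assume $1\le r\le200j$. Put $\la=p'-p$, $\nu=(2w-\la-r\rho)^*$ and $Y=M/m(t)$. Let $R$ be given by Proposition \ref{walk}, so that $R=O(H^{0.44})$. The probability that $\bar\phi$ takes $p,p',p'+r\rho$ to $x,y,y'$ is at most
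\begin{equation}\label{mass}
P^{-1}q^{-2(1+t)r}K_\la(x,y)A_{r\rho}(y,y')K_\nu(x,y')\pl P^{-1}K_\la(x,y)Y^{2R}(y,y')K_\nu(x,y').
\end{equation}
Here $\log_qK_\nu(x,y')=k(p'+r\rho,p+2w)$. By Lemma \ref{lip}, it suffices to show that the triples with
\begin{equation}\label{bad}
|\log_qK_\la(x,y)-\log_qK_\nu(x,y')|>\eta
\end{equation}
contribute a negligible amount to the sum of (\ref{mass}).

We first smooth the two kernels. Since $\|M\|\le4q$, we may define
$$\Phi=(K_\la+K_\nu)\sum_{i\ge0}(M/8q)^i.$$
Then $\Phi\ge K_\la+K_\nu$ and $\Phi\ge\Phi M/8q$. The second inequality gives
\begin{equation}\label{harnack}
\Phi(x,y')\ge q^{-5}\Phi(x,y)\qquad\text{for adjacent }y,y'.
\end{equation}
We claim that the rows $\Phi_x$ of $\Phi$ satisfy
\begin{equation}\label{moment}
\sum_x\langle Y^{R'}\Phi_x,\Phi_x\rangle\pl P\qquad\text{for }0\le R'\le4R.
\end{equation}
Indeed, the left side is a trace. The eigenvalue of $Y$ at $f$ has absolute value at most $m(t_f)/m(t)\le\max(1,q^{t_f-t})$. By (\ref{eig}), the eigenvalue of $K_\la$ has squared absolute value $\pl q^{2n+2t_fn}q^{2(t_f-t)(|\la|-n)}$, and likewise for $K_\nu$. So the trace is $\pl$ a sum of four terms $q^{2n-2ts}S(n+s)$ with $s=O(j+R)=o(W)$. The claim follows from Lemma \ref{period}.

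By (\ref{moment}), the triples with $K_\la(x,y)<q^{-\eta/2}\Phi(x,y)$ or $K_\nu(x,y')<q^{-\eta/2}\Phi(x,y')$ contribute $\pl q^{-\eta/2}$. For the other triples satisfying (\ref{bad}), the numbers $\log_q\Phi(x,y)$ and $\log_q\Phi(x,y')$ are $O(H)$ and differ by more than $\eta/2$.

Let $\Phi_{x,i}$ be the restriction of $\Phi_x$ to the set where $i\le\log_q\Phi_x<i+1$. It remains to bound $P^{-1}\sum_x\langle Y^{2R}\Phi_{x,i},\Phi_{x,i'}\rangle$ for $O(H^2)$ pairs of integers with $|i-i'|>\eta/2-1$. By (\ref{harnack}) the two supports are at distance at least $\eta/20$. Proposition \ref{carne} and (\ref{moment}) show that each of these terms is $\pl\exp(-\eta^2/3200R)$. This is negligible, because $\eta^2/R\ge H^{0.02}/C$.
\end{proof}

\subsection{Moving along the axis}
The vector $h$ is perpendicular to the period. Say that $p\in\Lambda$ is {\it spread} if, for all integers $r_0\le r\le j$,
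\begin{equation}\label{spread}
\max\big\{k(p+r\om_1,p+w),\ k(p-w,p-r\om_2)\big\}\le k(p,p+w)+tr/2.
\end{equation}

\begin{proposition}\label{axis}
Let $p\in\Lambda$ and $r_0\le s\le j$. With overwhelming probability, either $p$ is not spread or
$$k(p+sh,p+w)\le k(p,p+w)-s/3+3r_0.$$
\end{proposition}

\begin{proof}
We may take $p=0$. Fix vertices $x,y$ of $X_\G$ with $A_w(x,y)>0$. Let $\mathcal Y$ be the set of lifts $v$ of $y$ with $\tau(\tilde x,v)=w$; it has $A_w(x,y)$ elements. For $v\in\mathcal Y$, let $\xi_r(v)$ be the image of $r\om_1$ under a chart taking $0,w$ to $\tilde x,v$. By (B2) this is a well-defined point of level $r$ at $\tilde x$. Below, a vertex of $\B$ inside a matrix entry stands for its image in $X_\G$.

Call $v\in\mathcal Y$ {\it light} if
$$A_{w-r\om_1}(\xi_r(v),y)\le q^{-r-tr/2}A_w(x,y)\qquad\text{for }r_0\le r\le j.$$
Give each light $v$ the mass $1/A_w(x,y)$, and let $\mu_{xy}$ be the image of this measure under $\xi_s$. At most $A_{w-r\om_1}(\xi,y)$ elements of $\mathcal Y$ have $\xi_r(v)=\xi$. Hence $\mu_{xy}$ satisfies the hypothesis of Proposition \ref{incidence} with $\ve=q^{-tr_0/2}$.

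Now consider a flat with $\phi(0)=\tilde x$ and $\bar\phi(w)=y$. It is determined by the two elements $v=\phi(w)$ and $v'=\phi(-w)$ of $\mathcal Y$. The reflection $(a,b)\mapsto(-b,-a)$ belongs to the Weyl group, so
$$\xi_r(v)=\phi(r\om_1),\qquad\xi_r(v')=\phi(-r\om_2).$$
Thus (\ref{spread}) says exactly that $v$ and $v'$ are light. By (B1), $\ell=\phi(sh)$ is a line of level $s$ incident to both $\xi_s(v)$ and $\xi_s(v')$. The probability of failure is therefore at most
$$P^{-1}\sum_{x,y}A_w(x,y)^2\sum_\ell\mu_{xy}(\ell)^2,$$
where $\ell$ runs over the lines with $A_{w-sh}(\ell,y)>q^{3r_0-s/3}A_w(x,y)$.

Insert the bound of Proposition \ref{incidence}. The terms $e(\ell)$ contribute $\pl\ve$, which is negligible. The number of lines in the inner sum is at most
$$q^{s/3-3r_0}\,(A_{s\om_2}A_{w-sh})(x,y)/A_w(x,y).$$
By (\ref{trace}), the remaining terms contribute at most
$$8q^{-r_0-5s/3}P^{-1}\Tr(A_{s\om_2}A_{w-sh}A_w)\pl q^{-r_0+(t-2/3)s}\le q^{-r_0}.$$
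This is negligible as well.
\end{proof}

\section{The proof of the Main Theorem}

\subsection{Propagation of spread vertices}
Consider all instances of Lemmas \ref{lip} and \ref{super}, Propositions \ref{around} and \ref{axis}, and their duals, in which the elements of $\Lambda$ have coordinates at most $H^2$ in absolute value. There are $H^{O(1)}$ such instances, so some flat satisfies all of them. Fix such a flat. The rest of the argument is deterministic and uses only elements of $\Lambda$ of size $O(H)$.

By Proposition \ref{around} and Lemma \ref{lip}, adding a multiple of $\rho$ to {\it either} argument of $k$ changes it by $O(\eta)$, as long as the pair remains admissible.

\begin{lemma}\label{separate}
Suppose that the coordinates of $p_1-p_0$, $p_1'-p_0'$ and $p_0'-p_0-w$ are at most $5j$ in absolute value. Then
$$k(p_1,p_1')-k(p_0,p_1')=k(p_1,p_0')-k(p_0,p_0')+O(\eta).$$
\end{lemma}

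\begin{proof}
Put $\Delta(p_0,p_1)=k(p_1,p_1')-k(p_0,p_1')-k(p_1,p_0')+k(p_0,p_0')$. Suppose first that $p_1\le p_0$ and $p_0'\le p_1'$, and let $p_2=p_0-5j\rho$, so that $p_2\le p_1$. By Lemma \ref{super}, both $\Delta(p_0,p_1)$ and $\Delta(p_1,p_2)$ are at least $-2\eta$. Their sum is $\Delta(p_0,p_2)=O(\eta)$. Hence each of them is $O(\eta)$.

In general, pass from $p_0$ to $p_1$ through their coordinatewise minimum, and from $p_0'$ to $p_1'$ through their coordinatewise maximum. This writes $\Delta(p_0,p_1)$ as a signed sum of four expressions of the kind just treated. All the pairs involved are admissible.
\end{proof}

For integers $|s|\le2j$ put
$$\delta(p,s)=k(p+sh,p+w)-k(p,p+w).$$
Lemma \ref{lip} gives
\begin{equation}\label{dlip}
|\delta(p,s)|\le2|s|+O(\eta).
\end{equation}
Lemma \ref{separate} and the invariance in the direction $\rho$ give
\begin{equation}\label{cocycle}
\delta(p+r\rho+sh,s')=\delta(p,s+s')-\delta(p,s)+O(\eta)\qquad\text{for }|r|,|s|,|s'|\le j.
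\end{equation}

\begin{lemma}\label{criterion}
If $\delta(p,s)\le O(\eta)$ for $0\le s\le j/2$, then $p$ is spread.
\end{lemma}

\begin{proof}
Let $r_0\le r\le j$ and $s=\lfloor r/2\rfloor$. Up to one edge, $r\om_1$ equals $sh+s\rho$ and $-r\om_2$ equals $sh-s\rho$. Also, $k(p-w,p-r\om_2)=k(p-r\om_2,p+w)+O(\eta)$ by Lemma \ref{lip}. So both terms on the left side of (\ref{spread}) equal $k(p,p+w)+\delta(p,s)+O(\eta)$. Since $tr_0\ge\frac12H^{0.235}$, we have $\eta=o(tr_0)$, and the lemma follows.
\end{proof}

\begin{proposition}\label{step}
If $p$ is spread, there is an integer $s\in[j/20,j/2]$ such that $\delta(p,s)\le-j/100$ and $p+sh+r\rho$ is spread for every $0\le r\le j$.
\end{proposition}

\begin{proof}
Let $s$ maximize $\delta(p,\cdot)$ over the integers in $[j/20,j]$. Comparing with the left endpoint and using (\ref{dlip}), we get $\delta(p,s)\ge-j/10-o(j)$. Since $r_0=o(j)$, Proposition \ref{axis} gives $\delta(p,s)\le-s/3+o(j)$. Hence $s\le j/2$ and $\delta(p,s)\le-j/100$. By (\ref{cocycle}) and the choice of $s$, the vertex $p+sh+r\rho$ satisfies the hypothesis of Lemma \ref{criterion}.
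\end{proof}

The conclusion of Proposition \ref{step} restores its hypothesis exactly. So errors do not accumulate when it is applied repeatedly.

\subsection{Proof of the Main Theorem}
Let $s_0$ maximize $\delta(0,\cdot)$ over the integers in $[0,j]$, and put $p_0=s_0h$. If $s_0\le j/2$, then $p_0$ is spread by (\ref{cocycle}) and Lemma \ref{criterion}. Otherwise $\delta(p_0,-s)\le O(\eta)$ for $0\le s\le j/2$, and $p_0$ is spread in the dual sense. After interchanging the two types if necessary, we may assume that $p_0$ is spread.

Apply Proposition \ref{step} $O(H/j)$ times, with values of $r$ adding up to $n/2$. This produces a spread vertex on the line $p_0+w+\Z h$. To {\it advance} a spread vertex $p$ will mean to replace it by the spread vertex $p+sh$ of Proposition \ref{step}. Advancing whichever of our two vertices is behind, we reach after $O(H/j)$ steps spread vertices $p,p'$ with
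\begin{equation}\label{pair}
p'-p=w+ih,\qquad|i|\le j.
\end{equation}

If $i\ge0$, advance $p$. By Lemma \ref{separate}, $k(p,p')$ changes by $\delta(p,s)+O(\eta)$. If $i<0$, advance $p'$. By (\ref{exact}) and Lemma \ref{separate}, $k(p,p')=k(p',p+2w)$ changes by $\delta(p',s)+O(\eta)$. In both cases (\ref{pair}) is preserved and $k(p,p')$ decreases by at least $j/200$. After $O(H/j)$ such moves $k(p,p')$ is negative, contrary to (\ref{exact}).

Therefore (\ref{false}) is impossible. In other words, for $H$ large in terms of $q$,
\begin{equation}\label{final}
\sum_fN^{t_f}=S(H/2)<Nq^{6H^{0.9}}.
\end{equation}
For the remaining values of $N$ the sum is at most $N^2\le C$. This proves (\ref{main}).

Finally, the row sums of $L_E$ are $q^2$, so $\det(I-L_Eu^2)$ has no zero in $|u|<q^{-1}$. Hence the poles of $Z(X_\G,u)$ in $|u|\le q^{-\sigma}$ correspond to the eigenvalues of $L_E$ of absolute value at least $q^\sigma$. Recall that $L_E$ is the restriction of $L_1$ to an invariant subspace. By Proposition \ref{spectrum}, the number of these eigenvalues is at most
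$$6\,\#\{f:t_f\ge\sigma-1\}\le6N^{1-\sigma}\sum_fN^{t_f}.$$
The second assertion of the Main Theorem follows. \qed

\section{Consequences of the density theorem}

\subsection{Periodic flats and distances}
The function $S$ is nondecreasing, and $S(n)\le q^{2n-H}S(H/2)$ for $n\ge H/2$. So Proposition \ref{flats} and the Main Theorem give the following count.

\begin{corollary}
For all $n\ge1$, we have $P_n\le C\exp(C(\log N)^{9/10})\,(Nq^{2n}+q^{4n})$.
\end{corollary}

Up to the exponential factor, this is the bound which the Riemann hypothesis would give.

\begin{corollary}
As $N\to\infty$ with $q$ fixed, all but $o(N^2)$ pairs of vertices of $X_\G$ have graph distance within $8(\log_qN)^{9/10}$ of $\frac12\log_qN$.
\end{corollary}

\begin{proof}
A ball of radius $n$ has at most $C(n+1)q^{2n}$ vertices, which gives the lower bound. For the upper bound let $n=\lceil H/2+7H^{0.9}\rceil$. Normalize $A_{(n,0)}$, $A_{(n+1,0)}$, $A_{(n+2,0)}$ to have row sums $1$, and let $Q$ be their average. Then $Q$ annihilates the nonconstant trivial eigenfunctions. By Lemma \ref{T}, (\ref{eig}) and (\ref{final}),
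$$\sum_{x,y}\Big(Q(x,y)-\frac1N\Big)^2\pl q^{-2n}\sum_{t_f\le1/2}q^{2t_fn}\le q^{-n-H/2}S(H/2)\le q^{-H^{0.9}}.$$
Each pair at distance greater than $n+2$ contributes $N^{-2}$ to the left side.
\end{proof}

\subsection{Proof of Theorem \ref{SX}}
The lattice $\G_1$ is finitely generated and linear, hence residually finite. It has finitely many conjugacy classes of torsion elements, so it contains a torsion-free subgroup $\G_0$ of finite index. Since $m(\pi,\G)\le m(\pi,\G\cap\G_0)$, we may assume $\G_1=\G_0$. Then $\G$ satisfies (I) and (II), and $N$ is a fixed multiple of $[\G_1:\G]$.

Suppose first that $K'$ is the stabilizer of a vertex. The spherical constituents of $L^2(\G\backslash G)$, counted with multiplicity, correspond to the eigenfunctions $f$. By (\ref{eig}) and (B3), the spherical function attached to $f$ lies in $L^p(G)$ whenever $p(1-t_f)>2$. So $p(\pi)\ge p$ implies $t_f\ge1-2/p$, and (\ref{main}) gives the required bound.

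Golubev and Kamber \cite[Theorems 1.6 and 1.8]{GK} consider a sequence of finite index subgroups of a cocompact lattice in a semisimple group over a nonarchimedean local field, with indices tending to infinity. They prove that the bound for spherical representations implies the bound for representations with a $K'$-fixed vector, for arbitrarily small $K'$. Since $\G_1$ has finitely many subgroups of each index, their theorem applies to the sequence of all its finite index subgroups. \qed

\end{document}
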